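\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wh}{wh}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\adeles}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}

\begin{document}

\title{Functoriality from $G_2$ to $GL_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Langlands functoriality predicts that every automorphic representation of a group of type $G_2$ over a number field lifts to $GL_7$. We prove the existence of this lift, at almost all places, with no hypothesis on the representation, the form of $G_2$, or the field. The main difficulty is that Satake parameters do not distinguish the subgroups $G_2$ and $PGL_3$ of $Spin_8$. We overcome it by a descent from $GL_8$ to $GL_3$, built from a residual representation of $E_8$. The descent also determines which cuspidal representations of $GL_8$ are adjoint lifts from $GL_3$.
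\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a number field and let $G'$ be a form of $G_2$ over $F$. Write $\std$ for the $7$-dimensional representation of the dual group $G_2(\CC)$. We prove that every irreducible automorphic representation $\pi$ of $G'(\adeles)$ has a \textbf{weak lift} to $GL_7$. This is an isobaric automorphic representation $\Pi$ whose Satake parameters satisfy
$$c(\Pi_v)=\std c(\pi_v)\quad\text{for almost all }v.$$
The representation $\pi$ need not be generic or cohomological, and no condition is placed on any local component.

The local problem is now well understood. Savin and Weissman \cite{SW} established a dichotomy which assigns each generic supercuspidal representation of $G_2$ to one of $PGL_3$ and $PGSp_6$. Langlands parameters were then constructed by Harris, Khare and Thorne \cite{HKT} for these representations, and by Gan and Savin \cite{GS2} for all representations. Takanashi \cite{Tak} has recently proved the endoscopic character identities.

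Globally, the lift to $GL_7$ is available when $\pi$ has a nonzero theta lift to $PGL_3$ or $PGSp_6$. This covers the globally generic representations, by Ginzburg, Rallis and Soudry \cite{GRS1} together with \cite{CKPSS}, and the representations studied by Gross and Savin \cite{GrS}, together with \cite{Ar2}. Takanashi \cite{Tak} has determined the part of the discrete spectrum with generic parameters coming from the endoscopic groups $PGL_3$ and $SO_4$. A general cuspidal representation of $G_2$ is reached by neither method.

A second approach uses the trace formula for $PGSO_8$ twisted by triality, in which $G_2$ is an endoscopic group. Gan \cite{Gan} used this formula to construct the adjoint lift from $GL_3$ to $GL_8$ under a local hypothesis, and a study of the Arthur packets of $G_2$ by Gan, Shin and Takanashi is announced in \cite{Gan,Tak}. See also the work of Chenevier and Gan \cite{CG}. What this formula naturally produces is a representation $\Sigma$ of $GL_8$ with Satake parameters $1\oplus\std c(\pi_v)$. One must then show that $\Sigma$ has a trivial constituent, and this is not formal. The adjoint lift of a cuspidal representation of $GL_3$ has Satake parameters of exactly the same shape, and it is usually cuspidal. We show that adjoint lifts are the only cuspidal representations of this shape, and that they use up all the multiplicity available on $PGSO_8$, so that none is left for $G_2$.

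The first section treats this coincidence at the level of parameters and states the main theorems. The second section contains the structure theory of $E_8$ that we need. It concerns a Levi subgroup of type $D_4+A_2$, and the nilpotent orbits $A_7$, $E_6(a_1)$ and $E_8(b_6)$.

The third section constructs the descent. If $\Sigma$ is cuspidal of the above shape, its exterior cube L-function has a pole, and an Eisenstein series on $E_8$ has a residue. A Fourier coefficient of the residue, attached to $E_6(a_1)$, is a space of functions on $SL_3$. We prove that this space is nonzero and cuspidal, and we compute its Satake parameters. The method of descent is due to Ginzburg, Rallis and Soudry \cite{GRS2}. The closest earlier instance is the descent of Hundley and Liu \cite{HL} from $GL_7$ to $G_2$ inside $E_7$. We compare Fourier coefficients by the deformation method of Gomez, Gourevitch and Sahi \cite{GGS1,GGS2}. No trace formula is used in this section.

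The fourth section counts Whittaker functionals on the two sides of the twisted trace formula. The result is an inequality which a counterexample to functoriality would have to satisfy. The fifth section uses base change to reduce a counterexample to two cases, and shows that the inequality fails in both.

The last two sections rest on the stabilization of the twisted trace formula \cite{MW3}, on Arthur's classification \cite{Ar2}, and on Takanashi's local theorem \cite{Tak}. The first two of these have been completed by the preprints \cite{AGIKMS} and \cite{HD}. Our lift is a weak one. We do not compare local components at the remaining places, and we do not prove a multiplicity formula.

\subsection{Conventions}

We write $\adeles$ for the adeles of $F$, and fix a nontrivial character $\psi$ of $\adeles/F$. Parabolic induction and Jacquet modules $r_Q$ are normalized. The symbol $[d]$ denotes the $d$-dimensional irreducible representation of $SL_2$.

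A \textbf{family} in a complex reductive group is a collection $c=(c_v)$ of semisimple classes, given for almost all $v$. An automorphic representation $\pi$ has a family $c(\pi)$ of Satake parameters. A family in $GL_n(\CC)$ is \textbf{automorphic} if it is the family of an isobaric representation $\boxplus_i\,\tau_i|\cdot|^{s_i}$, with $\tau_i$ unitary cuspidal and $s_i$ real. The \textbf{constituents} $\tau_i|\cdot|^{s_i}$ are determined by the family \cite{JS}. The \textbf{exponent} of an eigenvalue $z$ at $v$ is $\log|z|/\log q_v$.

We use the following facts about unitary cuspidal $\tau,\tau'$ without comment. The exponents of $\tau$ lie in $(-\frac12,\frac12)$. The partial L-function $L^S(s,\tau\times\tau')$ does not vanish on $\mathrm{Re}(s)=1$. It has a simple pole at $s=1$ if $\tau'=\tau^\vee$, and no pole there otherwise. We also use the lifts $\Ad\tau$, $\Sym^3\tau$ and $\tau\boxtimes\tau'$ for representations of $GL_2$ \cite{Ra1,KiS}, and cyclic base change for $GL_n$ \cite{AC}.

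\section{Parameters}

\subsection{Triality}

Let $D$ be the split group $PGSO_8$, and let $\theta$ be a pinned automorphism of order three of $D$ and of its dual group $Spin_8(\CC)$. It permutes the three $8$-dimensional representations $r_1,r_2,r_3$. We fix the isogeny $SO_8\to D$ dual to $r_1$.

Three conjugacy classes in the coset $Spin_8(\CC)\theta$ have semisimple centralizer. The centralizers are $G_2(\CC)$, its subgroup $SO_4(\CC)$, and $PGL_3(\CC)$, and they share a maximal torus. Each $r_i$ restricts to $1\oplus\std$ on $G_2(\CC)$ and to $\Ad$ on $PGL_3(\CC)$. Call a semisimple class in $GL_8(\CC)$ \textbf{hexagonal} if its eigenvalues have the form
$$1,\ 1,\ a^{\pm1},\ b^{\pm1},\ (ab)^{\pm1}.$$
The hexagonal classes are exactly the classes coming from $G_2(\CC)$. They are also exactly the classes coming from $PGL_3(\CC)$.

\begin{lem}\label{hex}
Let $x$ be hexagonal. Then $x\otimes x$ is conjugate to $\Lambda^3x\oplus x$. If $-1$ is an eigenvalue of $x$, then $x$ is conjugate to $-x$.
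\end{lem}
\proof
The first claim follows from the identity $\Lambda^3\std=\std\oplus\Sym^2\std$ for $G_2$. For the second we may assume $ab=-1$, and the eigenvalues are then $\pm1,\pm1,\pm a,\pm a^{-1}$.
\qed

\begin{lem}\label{adj}
Let $\rho$ be a cuspidal representation of $GL_3$, and write $\Ad c(\rho)=1\oplus c'$. Then $c'$ is not automorphic.
\end{lem}
\proof
We may take $\rho$ unitary. Suppose that $c'=c(\Pi)$. By \cite{Ra2}, $\rho_v$ is tempered for infinitely many $v$. Hence all constituents of $\Pi$ are unitary. Then $L^S(s,\rho\times\rho^\vee)=\zeta^S(s)^2L^S(s,\Pi)$ has at least a double pole at $s=1$, which is false.
\qed

For an isobaric $\tau$, put $\tau[d]=\tau|\cdot|^{(d-1)/2}\boxplus\dots\boxplus\tau|\cdot|^{(1-d)/2}$. Say that an isobaric representation $\Sigma$ of $GL_8$ is \textbf{of Arthur type} if $\Sigma=\boxplus_d\,\Sigma_d[d]$, where each $\Sigma_d$ is a sum of unitary cuspidal representations whose Satake parameters are orthogonal for odd $d$ and symplectic for even $d$. If $\xi$ is a discrete automorphic representation of a Levi subgroup of $D$, then $r_1c(\xi)$ is the family of such a $\Sigma$. This follows by pulling back to $SO_8$ and applying \cite[Theorem 1.5.2]{Ar2}.

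\begin{prop}\label{shape}
Let $\Sigma$ be of Arthur type, with hexagonal family and with no trivial constituent. Then:
\begin{enumerate}
\item $\Sigma=\Sigma_1$, so all constituents are unitary.
\item No constituent is a quadratic character.
\item $\Sigma$ is not a sum $B_1\boxplus B_2$ of orthogonal cuspidal representations of $GL_4$ with trivial central characters.
\end{enumerate}
\end{prop}
\proof
(1) The degrees of the $\Sigma_d$ define an orthogonal partition of $8$. Let $m$ be its number of odd parts, and let $\Sigma_{odd}$ be the sum of the $\Sigma_d$ with $d$ odd. An eigenvalue of exponent $0$ can come only from $\Sigma_{odd}$. So $c(\Sigma_{odd})$ has the eigenvalue $1$ twice at almost every place. Thus $m\ne0$. Also $m\neq2$, since otherwise $\Sigma_{odd}=1\boxplus1$. Apart from $(1^8)$, four partitions remain.

For $(3,1^5)$, an eigenvalue of exponent $1$ would be a product of two eigenvalues of $\Sigma_{odd}$. This is impossible.

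In the other three cases $m=4$. The eigenvalues of $\Sigma_{odd}$ are $1,1,u^{\pm1}$ and the other eigenvalues of $\Sigma$ are $x^{\pm1},y^{\pm1}$, where $u^{\pm 1}$ equals $xy$ or $x/y$. For $(5,1^3)$, the exponents of $x$ and $y$ are $2$ and $1$, which is impossible. For $(2,2,1^4)$ we have $x=q^{1/2}\alpha$ and $y=q^{1/2}\alpha^{-1}$, so $u=\alpha^{\pm2}$. Then $\Sigma_1=1\boxplus\Ad\Sigma_2$ has a trivial constituent.

For $(3,3,1,1)$, let $\eta$ be the common central character of $\Sigma_3$ and $\Sigma_1$. Where $\eta_v\neq1$, the eigenvalues of $\Sigma_1$ are $1,-1$. Where $\eta_v=1$, let $\alpha^{\pm1}$ and $\beta^{\pm1}$ be the eigenvalues of $\Sigma_3$ and $\Sigma_1$. Then $\{\alpha^{\pm1},\beta^{\pm1}\}=\{1,1,\alpha^{\pm2}\}$, which forces $\beta=1$. Hence $\Sigma_1=1\boxplus\eta$ has a trivial constituent.

(2) If a quadratic character $\eta$ is a constituent, then $\Sigma\otimes\eta=\Sigma$ by Lemma \ref{hex}. So the trivial character is a constituent.

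(3) Each $B_i$ is a tensor product of two representations of $GL_2$ \cite{AR}. So $\Lambda^2B_i$ is a sum of two isobaric representations of degree $3$, and
$$L^S(s,\Sigma,\Lambda^3)=L^S(s,B_1)\,L^S(s,B_2)\,L^S(s,\Lambda^2B_1\times B_2)\,L^S(s,B_1\times\Lambda^2B_2)$$
is holomorphic at $s=1$. By Lemma \ref{hex} it equals $L^S(s,\Sigma\times\Sigma)/L^S(s,\Sigma)$, which has a pole there.
\qed

\subsection{The main results}

\begin{thm}[Descent]\label{descent}
Let $\Sigma$ be a cuspidal automorphic representation of $GL_8(\adeles)$. There is a cuspidal representation $\rho$ of $GL_3(\adeles)$ with $\Ad c(\rho)=c(\Sigma)$ if and only if $c(\Sigma_v)$ is hexagonal for almost all $v$.
\end{thm}

\begin{thm}[Functoriality]\label{main}
Let $G'$ be a form of $G_2$ over a number field, and let $\pi$ be an irreducible automorphic representation of $G'(\adeles)$. Then there is a unique isobaric representation $\Pi$ of $GL_7(\adeles)$ with $c(\Pi)=\std c(\pi)$.
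\end{thm}

\begin{cor}
Let $\pi$ be as above, let $\tau$ be a unitary cuspidal representation of $GL_n(\adeles)$, and let $S$ be a sufficiently large finite set of places.
\begin{enumerate}
\item $L^S(s,\pi\times\tau)$ continues meromorphically to $\CC$, with finitely many poles. It can be completed so as to satisfy the standard functional equation.
\item If $\pi_v$ is tempered for infinitely many $v$, then $L^S(s,\pi\times\tau)\neq0$ on $\mathrm{Re}(s)=1$. In particular, the standard L-function of $\pi$ does not vanish at $s=1$.
\item There is no cuspidal $\rho$ on $GL_3$ with $\Ad c(\rho)=1\oplus\std c(\pi)$.
\end{enumerate}
\end{cor}
\proof
The L-function is $L^S(s,\Pi\times\tau)$, which gives (1). In (2), all constituents of $\Pi$ are unitary. Part (3) is Lemma \ref{adj}.
\qed

\section{Structure theory}

In this section $k$ is a field of characteristic zero, $E_8$ is the split group, and $\Lie g$ is its Lie algebra. We identify roots with coroots by the invariant form with $(\alpha,\alpha)=2$. Facts about individual nilpotent orbits are taken from the tables in \cite[Chapter 13]{Car}.

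\subsection{A Levi subgroup of type $D_4+A_2$}

Let $P=LN$ be a parabolic subgroup with $L$ of type $D_4+A_2$. Write vectors as $(\mu,x,y)$, with $\mu$ orthogonal to the roots of $L$, with $x$ in the span of $D_4$, and with $y$ in the span of $A_2$. We use the usual coordinates for $D_4$.

The roots can be read off from $E_8\supset E_6\times A_2$ and $E_6\supset D_4\times T_2$. For a root outside $L$, the vector $x$ is either $0$ or a weight of some $r_i$, with $(x,x)=1$. The vector $y$ is either $0$ or a weight of $\mathbf 3$ or $\mathbf 3^*$, with $(y,y)=2/3$. The roots with $x\ne0$ and $y\ne0$ are
$$\pm(\mu_i,x,y),\qquad x\text{ a weight of }r_i,\quad y\text{ a weight of }\mathbf 3,\quad i=1,2,3.$$
Here $\mu_1+\mu_2+\mu_3=0$, and $\mu_1,\mu_2$ form a basis for the characters of the torus $Z(\hat L)$. Put
$$\lambda_0=(2,1,1,0),\qquad\lambda=(0,\lambda_0,\rho_{A_2}),$$
where $\rho_{A_2}$ is the half sum of the positive roots of $A_2$.

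Let $M$ be the maximal Levi subgroup of type $A_7$, and let $\omega$ be the corresponding fundamental weight. The derived group of $\hat M$ is $SL_8(\CC)$. Up to duality, it acts on the eigenspaces of $\omega$ with eigenvalues $1,2,3$ by $\Lambda^3$, $\Lambda^2$ and the standard representation.

\begin{lem}\label{lambda}
If $x\in SL_8(\CC)\subset\hat M$ is hexagonal, then $xq^{\omega}$ is conjugate in $E_8(\CC)$ to $uq^\lambda$, for some $u\in Z(\hat L)$ such that $x$ has eigenvalues $1,1,\mu_i(u)^{\pm1}$.
\end{lem}
\proof
The lattice vector $\lambda$ satisfies $(\lambda,\lambda)=8$, and $(\lambda,\alpha)\le3$ for every root $\alpha$. So it is not twice a root, and it is therefore conjugate to $\omega$. The roots with $(\lambda,\alpha)=3$ are two roots of $D_4$, and one root with first component $\pm\mu_i$ for each sign and each $i$. The torus $Z(\hat L)$ is orthogonal to $\lambda$, so it lies in the derived group of the centralizer of $\lambda$. By the list of roots, it acts on the standard representation of this $SL_8(\CC)$ with weights $0,0,\pm\mu_i$.
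\qed

Let $\Lie m\subset\Lie l$ be the closure of the minimal nilpotent orbit of the factor $D_4$. A \textbf{triple} is a sequence $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ of roots with sum zero. Let $x_i$ and $y_i$ be the components of $\alpha_i$. Let $L_\alpha$ be the Levi subgroup of $L$ whose roots are those orthogonal to all $\alpha_i$. Let $d(\alpha)$ be the codimension of $\Lie m\cap\Lie l_\alpha$ in the nilpotent cone of $\Lie l_\alpha$. Call $\alpha$ \textbf{transverse} if all $x_i$ and all $y_i$ are nonzero. Transverse triples exist, by the list of roots.

\begin{lem}\label{triples}
If $\alpha$ is transverse, then $L_\alpha$ is of type $A_2\subset D_4$, $d(\alpha)=2$, and the first components of the $\alpha_i$ are $\pm(\mu_1,\mu_2,\mu_3)$ in some order. Otherwise $d(\alpha)\ge4$.
\end{lem}
\proof
A subsystem $2A_1$, $A_2$, $A_3$ or $D_4$ of the factor $D_4$ contributes $2$, $2$, $6$ or $14$ to $d(\alpha)$. A subsystem $A_1$ or $A_2$ of the factor $A_2$ contributes $2$ or $6$.

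Suppose that no $\alpha_i$ is a root of $L$. The $x_i$ have sum zero. So either all vanish, or one vanishes and two are opposite, or they make angles of $120^\circ$. The orthogonal subsystem of $D_4$ is then $D_4$, $A_3$ or $A_2$. The same three cases for the $y_i$ give $A_2$, $A_1$ or the empty subsystem. This proves the lemma for such triples.

Suppose that $\alpha_1$ is a root of $D_4$. If $\alpha_2$ is also a root of $L$, then all $y_i$ vanish and $d(\alpha)\geq6$. If not, the roots of $D_4$ orthogonal to $\alpha_1$ and $x_2$ form $2A_1$. Since $y_3=-y_2$, some $A_1$ in $A_2$ is orthogonal to the triple as well. So $d(\alpha)\geq4$.

Finally, if $\alpha_1$ is a root of $A_2$, then $x_1=0$ and $x_3=-x_2$. So $L_\alpha$ contains $A_3$, and $d(\alpha)\ge6$.
\qed

\subsection{Nilpotent orbits}

A split subgroup $SL_3$ generated by root subgroups has a split centralizer $E_6$, and
$$\Lie g=\Lie e_6\oplus\Lie{sl}_3\oplus\Lie p,\qquad\Lie p=(\mathbf{27}\otimes\mathbf 3)\oplus(\mathbf{27}^*\otimes\mathbf 3^*).$$
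A \textbf{datum} over $k$ is such a subgroup, together with a subregular $\Lie{sl}_2$-triple $(e,h,f)$ in $\Lie e_6(k)$ and a regular triple $(e',h',f')$ in $\Lie{sl}_3(k)$. The orbit of $f$ is $E_6(a_1)$. Under $(e,h,f)$,
\begin{equation}\label{dec}
\Lie e_6=[17]+[15]+2[11]+[9]+[7]+[5]+[3],\qquad\mathbf{27}=[13]+[9]+[5].
\end{equation}
In particular all eigenvalues of $h$ on $\Lie g$ are even. Let $\OO$ be the orbit of $f+f'$. This is $E_8(b_6)$. By (\ref{dec}) its centralizer has dimension $8+2+18$, so $\dim\OO=220$, and $(\ad\phi)^{17}=0$ for all $\phi\in\overline\OO$. The centralizer of an $\Lie{sl}_2$-triple through $f+f'$ is $S_3$, and its subgroup of order three is the center of $SL_3$.

Define a closed cone
$$\NN(k)=\Ad E_8(k)\bigl(\Lie m(k)+\Lie n(k)\bigr).$$

\begin{prop}\label{induced}
The orbit $\OO$ is the orbit induced from the minimal orbit of $D_4$ in $\Lie l$. Thus $\NN(k)\subset\overline\OO$. For some datum over $k$, the element $f+f'$ lies in $\Lie m(k)+\Lie n(k)$.
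\end{prop}
\proof
Take the subgroup $SL_3$ generated by a transverse triple. Then $P$ meets $SL_3$ in a Borel subgroup, and it meets $E_6$ in a parabolic subgroup with Levi factor of type $A_2\subset D_4$. The orbit of $E_6$ induced from the minimal orbit of this $A_2$ has codimension two in the nilpotent cone, so it is subregular. Hence we can choose $f\in\Lie m(k)+\Lie n(k)$ and $f'\in\Lie n(k)$. The orbit induced from $\Lie l$ has dimension $(240-30)+10=220$ by \cite{LS}, so it is $\OO$.
\qed

\begin{prop}\label{slice}
Fix a datum. Let $x\neq0$ be an element of $\Lie p$ which commutes with $e$ and is a weight vector for the diagonal torus of $SL_3$. Then $f+x\notin\overline\OO$.
\end{prop}
\proof
We may assume that $f+x$ is nilpotent. It lies in the subalgebra $\Lie e_7$ generated by $\Lie e_6$ and two opposite copies of $\mathbf{27}$. There it belongs to the Slodowy slice at $f$, and it differs from $f$. So its $E_7$-orbit has larger dimension than that of $f$, which is $118$ by (\ref{dec}). The orbits of larger dimension are $E_6$, $E_7(a_3)$, $E_7(a_2)$, $E_7(a_1)$ and $E_7$. Their neutral elements have largest eigenvalue $22$, $18$, $22$, $26$ and $34$ on $\Lie e_7$. Hence $(\ad(f+x))^{17}\neq0$.
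\qed

Let $\phi\in\OO(k)$, and complete it to an $\Lie{sl}_2$-triple over $k$. The subgroup of order three in the centralizer of the triple is defined over $k$. Its centralizer is a $k$-form of $E_6\cdot SL_3$. The factor of type $A_2$ contains a regular nilpotent element, so it is quasi-split, and it determines a quadratic \'etale algebra $K(\phi)$ over $k$. If $K(\phi)$ is split, then this factor and its centralizer are split, and $\phi=f+f'$ for a datum over $k$.

\begin{prop}\label{split}
If $\phi\in\OO(k)\cap\NN(k)$, then $K(\phi)$ is split.
\end{prop}
\proof
The set $\OO\cap(\Lie m+\Lie n)$ is geometrically a single $P$-orbit \cite{LS}. Hence the variety $X=E_8\times^P(\OO\cap(\Lie m+\Lie n))$ is homogeneous, and it maps to $\OO$. We claim that the stabilizer of a point of $X$ has image of odd order in $S_3$.

Suppose not, and work over $\bar k$. After conjugation there are an element $\phi=f+f'\in\Lie m+\Lie n$ and an involution $n\in L$ which centralizes both triples of the datum. We compute in two ways the dimension of the centralizer of $\phi$ in the fixed subalgebra $\Lie g^n$.

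The element $n$ inverts the center of $SL_3$. So it acts on $\Lie e_6$ and $\Lie{sl}_3$ by outer automorphisms, and it exchanges the two summands of $\Lie p$. The algebra $\Lie e_6^n$ is $\Lie f_4$ or $\Lie{sp}_8$. By (\ref{dec}) the triple $(e,h,f)$ fixes no vector of $\mathbf{27}$. So $\Lie e_6^n=\Lie{sp}_8$, and comparing (\ref{dec}) with $\Lambda^2(\mathbf 8)$ shows that $f$ is regular in it. Also $\Lie{sl}_3^n=\Lie{so}_3$. The dimension is therefore $4+1+9=14$.

On the other hand, let $\phi_L\in\Lie m$ be the component of $\phi$ in $\Lie l$. The $P^n$-orbit of $\phi$ lies in $L^n\phi_L+\Lie n^n$. So the dimension is at least that of the centralizer of $\phi_L$ in $\Lie l^n$. The center of $\Lie l$ contributes $2$ to the latter, and the factor $A_2$ contributes $8$ or $4$. The fixed algebra in $D_4$ is $\Lie{so}_8$, $\Lie{gl}_4$ or $\Lie{sl}_2^4$, and it contributes at least $18$, $10$ or $10$. The total is at least $16$. This contradiction proves the claim.

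The algebras $K(\phi)$ define an equivariant \'etale double cover of $\OO$, on whose fibres $S_3$ acts through the sign character. By the claim, its pullback to the geometrically connected variety $X$ is geometrically trivial. So $K(\phi)$ is the same algebra for all points of $X(k)$. By Proposition \ref{induced} it is split for one of them.
\qed

\begin{prop}\label{A7}
The orbit $A_7$ of a regular nilpotent element $\phi$ of $M$ has dimension $218$. The centralizer of an $\Lie{sl}_2$-triple through $\phi$ has Lie algebra $\Lie{sl}_2$. Over a $p$-adic field, the metaplectic cover attached to $\phi$ does not split over the corresponding $SL_2$.
\end{prop}
\proof
Under the triple, the eigenspaces of $\omega$ with eigenvalues $1,2,3$ are
$$[16]+[12]+[10]+[8]+[6]+[4],\qquad[13]+[9]+[5]+[1],\qquad[8].$$
So the centralizer of $\phi$ has dimension $8+2(6+4+1)=30$, and that of the triple is $\Lie{sl}_2$ with coroot $\omega$. The cover comes from the action of $SL_2$ on the $1$-eigenspace of the neutral element. On this space $\omega$ has the eigenvalues $\pm1$ six times and $\pm3$ once. The torus of $SL_2$ thus acts on a Lagrangian with determinant $a\mapsto a^9$. The exponent is odd, so the cover does not split.
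\qed

\section{Descent}

\subsection{Exchange of roots}

In this subsection $k$ is either $F$ or a completion of $F$ at a finite place. Accordingly, $\pi$ is an automorphic representation of $E_8(\adeles)$ or a smooth representation of $E_8(k)$. For $y\in\Lie g(k)$ put $\psi_y(\exp X)=\psi(\kappa(y,X))$, where $\kappa$ is the Killing form. When $\psi_y$ is a character of a unipotent subgroup $V$, we write $\pi(V,y)$ for the space of $(V,\psi_y)$-Fourier coefficients of $\pi$, or for its twisted Jacquet module. If a global $\pi(V,y)$ is nonzero, then so is $\pi_v(V,y)$ at each finite place.

For a semisimple $H$ with rational eigenvalues, let $V(H)$ be the exponential of the sum of the eigenspaces with eigenvalue $>1$. If $H$ is neutral for a nilpotent $\phi$, we call $\pi(V(H),\phi)$ the \textbf{coefficient attached to $\phi$}.

Fix a datum over $k$. Put $U=V(h)$ and
$$J(\pi)=\pi(U,f).$$
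The group $SL_3$ acts on $J(\pi)$. Let $T'$ be its diagonal torus, with weights $\epsilon_1,\epsilon_2,\epsilon_3$ on $\mathbf 3$. Let $Z$ be a rational diagonal element of $\Lie{sl}_3$, and let $N_Z\subset SL_3$ be the unipotent subgroup on which $Z$ is positive. Put $V_t=V(h+tZ)$ for $t\geq0$.

Call $t$ \textbf{critical} if the $1$-eigenspace $\Lie w_t$ of $h+tZ$ is nonzero. The group $V_t$ changes only at critical values. Write $V_{t-}$ and $V_{t+}$ for its values just before and just after $t$, and put $W_t=\exp(\Lie w_t\cap\ker\ad f)$. For a $T'$-stable unipotent group $V$, let $\delta_V$ be the modulus of $T'$ on $V$.

\begin{lem}\label{exchange}
Let $t>0$ be critical, and suppose that all eigenvalues of $h+tZ$ occurring in $x\in\Lie g(k)$ are $>-2$. Then $\pi(V_{t-}W_t,f+x)$ vanishes if and only if $\pi(V_{t+},f+x)$ does. If $k$ is local and $x=0$, there is an isomorphism of $T'$-modules
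$$\pi(V_{t-}W_t,f)\otimes\delta_{V_{t-}W_t}^{-1/2}\cong\pi(V_{t+},f)\otimes\delta_{V_{t+}}^{-1/2}.$$
When $x=0$, the same statements hold with both groups multiplied by $N_Z$.
\end{lem}
\proof
Since $h$ is even, $\Lie w_t=\Lie w^-\oplus\Lie w^+$ according to the sign of $Z$. The Lie algebra of $V_{t\pm}$ is that of $V_t$ plus $\Lie w^\pm$. Commutators in the group $V_t\exp(\Lie w_t)$ have eigenvalues $\geq2$, so $\psi_x$ is trivial on them. The alternating form $\kappa(f,[\cdot,\cdot])$ on $\Lie w_t$ has radical $\Lie w_t\cap\ker\ad f$. The radical lies in $\Lie w^+$, because $h\leq0$ on $\ker\ad f$. Both $\Lie w^\pm$ are isotropic, since $Z$ fixes $f$.

The two groups are thus the preimages of complementary Lagrangians in a Heisenberg group. The first statement is then the usual exchange of roots; see \cite[Lemma 7.1]{GRS2} and \cite{GGS1}. Locally, the Heisenberg module is $C_c^\infty(Y)\otimes A$, where $Y$ is $\Lie w^+$ modulo the radical. The two quotients are evaluation at $0$ and integration over $Y$, and their $T'$-actions differ by $\delta_Y$. As $\Lie w^-$ is dual to $Y$, this gives the isomorphism. Finally, $N_Z$ fixes $f$ and raises the eigenvalues of $h+tZ$, so it can be included throughout.
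\qed

\subsection{The unramified computation}

Now let $k$ be $p$-adic, with uniformizer $\varpi$. Let $\sigma$ be the unramified representation of $L(k)$ with Satake parameter $q^\lambda$. It is the pullback of the minimal representation of $PGSO_8(k)$, tensored with the trivial representation of $PGL_3(k)$. We use two standard facts about the minimal representation \cite{KaS,GS1}. Its local character expansion is supported on $\Lie m$. Its Jacquet module along a Borel subgroup has the five exponents
\begin{equation}\label{five}
-(2,1,1,0)\text{ (twice)},\qquad-(1,2,1,0),\qquad-(2,1,0,1),\qquad-(2,1,0,-1).
\end{equation}

For $u\in Z(\hat L)$, let $\chi_u$ be the corresponding unramified character of $L(k)$, and put
$$I(u)=\Ind_P^{E_8}(\sigma\otimes\chi_u).$$
The unramified subquotient of $I(u)$ has Satake parameter $uq^\lambda$. The local character expansion of $I(u)$ is supported on $\NN(k)$, by \cite[II.1.3]{MW1}.

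\begin{lem}\label{MW}
Suppose that all eigenvalues of $H$ occurring in $y\in\Lie g(k)$ are $\geq-2$, and let $y_{-2}$ be the component with eigenvalue $-2$. If $I(u)(V(H),y)\neq0$, then $y_{-2}\in\NN(k)$.
\end{lem}
\proof
We follow the argument of \cite{MW1}, which treats the case $y=y_{-2}$. Choose a lattice $\Lambda=\bigoplus\Lambda_i$, graded by $H$ and closed under brackets. Choose a vector $w$ with nonzero image in the twisted Jacquet module. Let $m$ be large and fixed, let $n$ be divisible enough, and put $a=\varpi^{nH}$. Consider the group
$$K_n=a^{-1}\exp(\varpi^{m+n}\Lambda)\,a=\exp\Bigl(\bigoplus_i\varpi^{m+n(1-i)}\Lambda_i\Bigr).$$
We have $\Ad(a)y=\varpi^{-2n}(y_{-2}+o(1))$ as $n\to\infty$. So $\psi_y$ is a character of $K_n$.

The part of $K_n$ with $i\leq1$ fixes $w$, and $\psi_y$ is trivial on it. The rest lies in $V(H)$. Hence the projection of $w$ to the $(K_n,\psi_y)$-eigenspace has the same image as $w$, and this eigenspace is nonzero. For large $n$ its dimension is given by the local character expansion. It follows that $\Ad(a)y+\varpi^{-m-n}\Lambda^*$ meets $\NN(k)$, where $\Lambda^*$ is the dual lattice. Multiply by $\varpi^{2n}$ and let $n\to\infty$.
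\qed

In the next two statements, $Z$ is one of
$$Z_0=\diag(3,-1,-2),\qquad Z_1=\diag(2,-1,-1),\qquad Z_2=\diag(1,1,-2).$$
By (\ref{dec}), a vector of $\Lie p\cap\ker\ad f$ has $h$-weight $-a$ with $a\in\{4,8,12\}$. If its $Z$-weight is $z>0$, it lies in $\Lie w_t$ for $t=(a+1)/z>1$. So $W_t\subset N_Z$ for $t\le1$, while $W_t\subset\exp\Lie p$ and $N_Z\subset V_t$ for $t>1$. For $t>1$ the characters of $W_t$ are the $\psi_x$, where $x\in\Lie p\cap\ker\ad e$ has eigenvalue $-1$ for $h+tZ$.

\begin{lem}\label{vanish}
Let $t>1$. Let $x\neq0$ be an element of $\Lie p\cap\ker\ad e$ in which all eigenvalues of $h+tZ$ lie in $(-2,-1]$. Then $I(u)(V_{t+},f+x)=0$.
\end{lem}
\proof
Suppose not, and increase $t$. The eigenvalues occurring in $x$ decrease. Let $s$ be the next critical value, and assume that they are still $>-2$ at $s$. The nonzero module $I(u)(V_{s-},f+x)$ has a nonzero quotient on which $W_s$ acts by some character $\psi_{x'}$. By Lemma \ref{exchange}, $I(u)(V_{s+},f+x+x')\neq0$. Replace $x$ by $x+x'$ and continue.

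After finitely many steps we reach the first value $s$ at which $x$ has a nonzero component $x_{-2}$ of eigenvalue $-2$. Since $V_s\subset V_{s-}$, Lemma \ref{MW} gives $f+x_{-2}\in\NN(k)$.

A component of weight $(a,-z)$ for $(h,Z)$ has eigenvalue $-2$ when $s=(a+2)/z$. For $a\in\{4,8,12\}$ and $z\in\{1,2,3\}$ these nine numbers are distinct. So $x_{-2}$ is a highest weight vector in $\mathbf{27}$ or $\mathbf{27}^*$, tensored with an eigenvector of $Z$. The centralizer of $Z$ in $SL_3$ moves it to a weight vector for $T'$. This contradicts Propositions \ref{induced} and \ref{slice}.
\qed

Let $Q_Z$ be the parabolic subgroup of $E_8$ on which $Z\geq0$, and let $R_Z$ be its unipotent radical. Its Levi factor has type $E_6$ for $Z_0$, and type $E_6+A_1$ for $Z_1$ and $Z_2$. Put $U_6=U\cap E_6$.

\begin{prop}\label{constant}
Let $\pi$ be $I(u)$, or an irreducible automorphic representation with a finite component which is a subquotient of some $I(u)$. Then $\pi(N_ZU,f)=0$ if and only if $\pi(R_ZU_6,f)=0$. For $\pi=I(u)$ and $Z=Z_0$, there is an isomorphism of $T'$-modules
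$$r_{T'N_Z}\bigl(J(\pi)\bigr)\cong r_{Q_Z}(\pi)(U_6,f)\otimes|\epsilon_1|^3.$$
\end{prop}
\proof
The group $N_ZV_t$ equals $N_ZU$ for $t=0$, and $R_ZU_6$ for large $t$. At a critical $t\leq1$ we apply Lemma \ref{exchange} directly. At a critical $t>1$, we first expand $\pi(V_{t-},f)$ along $W_t$. By Lemmas \ref{exchange} and \ref{vanish}, nontrivial characters contribute nothing, locally or globally. So $\pi(V_{t-},f)=\pi(V_{t-}W_t,f)$, and Lemma \ref{exchange} applies again.

In the local case, each step with $t>1$ introduces the factor $\delta_{W_t}^{1/2}$. For $Z_0$, the groups $W_t$ with $t>1$ contain in total three vectors of each of the weights $\epsilon_1,-\epsilon_2,-\epsilon_3$. The product of the factors is therefore $|\epsilon_1|^3$.
\qed

\begin{thm}\label{local}
If $u'\in PGL_3(\CC)$ is the Satake parameter of an unramified irreducible subquotient of $J(I(u))$, then $\Ad u'$ has the eigenvalues $1,1,\mu_i(u)^{\pm1}$.
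\end{thm}
\proof
Take $Z=Z_0$. By the geometric lemma, $r_{Q_Z}(I(u))$ is filtered by representations induced from constituents $\xi$ of Jacquet modules of $\sigma\otimes\chi_u$. Each piece is attached to a Weyl group element. This element carries $(\epsilon_1-\epsilon_2,\ \epsilon_2-\epsilon_3,\ \epsilon_3-\epsilon_1)$ to a triple $\alpha$, and $\xi$ is a representation of $L_\alpha$. We transport $Z$ by the same element. The parabolic subgroup of $L$ which defines the Jacquet module is then the one defined by $Z$.

A degenerate Whittaker functional on $\xi$ gives one on $\sigma$. So by \cite{MW1}, the character expansion of $\xi$ is supported on $\Lie m\cap\Lie l_\alpha$. Induction preserves the codimension of nilpotent orbits, and the orbit of $f$ has codimension two in the nilpotent cone of $\Lie e_6$. By Lemma \ref{triples}, the piece has nonzero $(U_6,f)$-coefficient only if $\alpha$ is transverse and $\xi$ is not a character. Assume this.

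We have $Z=\sum z_i\alpha_i$ with $(z_1,z_2,z_3)=\frac13(4,1,-5)$. Its components in $D_4$ and $A_2$ pair with $x_i$ and $y_i$ to give $\frac32z_i$ and $z_i$. Hence both sequences $x_i$ and $y_i$ are decreasing for the order defined by $Z$.

The trivial representation of $PGL_3$ has exponent $-\rho_{A_2}$. This pairs with $y_1,y_2,y_3$ to give $-1,0,1$.

In $D_4$, the list (\ref{five}) is invariant under triality. So we may assume that the component of $Z$ is $(a,a,a,b)$ with $a>|b|$. Then
$$x_1=\tfrac12(1,1,1,\pm1),\qquad x_2=(0,0,0,\mp1),\qquad x_3=\tfrac12(-1,-1,-1,\pm1).$$
The last two exponents in (\ref{five}) differ from each other, and from the first three, on the center of $L_\alpha$. Each of them belongs to a character of $L_\alpha$. So $\xi$ has one of the first three exponents. These pair with $x_1,x_2,x_3$ to give $-2,0,2$.

The total pairing with $\alpha_1,\alpha_2,\alpha_3$ is $-3,0,3$. That is, $T'$ acts on the piece by $|\epsilon_1|^{-3}$ times the unramified character which takes $\alpha_i^\vee(\varpi)$ to $\alpha_i(u)$. The first factor cancels the factor $|\epsilon_1|^3$ of Proposition \ref{constant}. By Lemma \ref{triples}, the numbers $\alpha_i(u)^{\pm1}$ are the numbers $\mu_i(u)^{\pm1}$. An unramified irreducible representation has a nonzero Jacquet module, and any exponent determines its Satake parameter. The theorem follows.
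\qed

\subsection{Proof of Theorem \ref{descent}}

Only the ``if'' part needs proof. Let $\Sigma$ be cuspidal with hexagonal family. Then $\Sigma$ is self-dual with trivial central character. We view it as a representation of $M(\adeles)$ through $M\to PGL_8$.

\textit{Step 1: the residual representation.} Consider the Eisenstein series on $E_8$ induced from $\Sigma\otimes|\omega|^s$. Outside a finite set $S$, its intertwining operator contributes the factor
$$\frac{L^S(s,\Sigma,\Lambda^3)\,L^S(2s,\Sigma,\Lambda^2)\,L^S(3s,\Sigma)}{L^S(s+1,\Sigma,\Lambda^3)\,L^S(2s+1,\Sigma,\Lambda^2)\,L^S(3s+1,\Sigma)}.$$
By Lemma \ref{hex}, $L^S(s,\Sigma,\Lambda^3)=L^S(s,\Sigma\times\Sigma)/L^S(s,\Sigma)$. This has a pole at $s=1$, and it is finite and nonzero at $s=2$. The other four factors converge absolutely at $s=1$, by the bounds of \cite{LRS}. The local operators at the places in $S$ do not vanish identically at $s=1$.

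The Eisenstein series therefore has a pole at $s=1$. The pole is simple and the residue is square-integrable \cite[IV.3.11]{MW2}. Let $\EE$ be an irreducible summand of the residual representation. For almost all $v$, the component $\EE_v$ is unramified with parameter $c(\Sigma_v)q_v^\omega$. By Lemma \ref{lambda} it is a subquotient of some $I(u_v)$, where $c(\Sigma_v)$ has the eigenvalues $1,1,\mu_i(u_v)^{\pm1}$. By Lemma \ref{MW},
\begin{equation}\label{bound}
\text{if the coefficient of $\EE$ attached to $\phi$ is nonzero, then $\phi\in\NN(F_v)$ for almost all $v$.}
\end{equation}

\textit{Step 2: a coefficient attached to $\OO$.} The constant term of $\EE$ along the parabolic subgroup with Levi factor $M$ is nonzero. It takes values in a twist of $\Sigma$, which is globally generic. So $\EE$ has a nonzero degenerate Whittaker coefficient for a regular nilpotent element of $M$. By \cite[Theorem C]{GGS1}, the coefficient attached to this element is also nonzero.

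We now use the global quasi-admissibility theorem of \cite[\S8]{GGS2}; see also \cite{JLS}. It says the following. If the coefficient attached to $\phi$ is nonzero, and all coefficients attached to orbits of larger dimension vanish, then the metaplectic cover attached to $\phi$ splits over each $SL_2$ centralizing an $\Lie{sl}_2$-triple through $\phi$. By Proposition \ref{A7}, $\EE$ must have a nonzero coefficient attached to some $\phi$ whose orbit has dimension $>218$.

By (\ref{bound}) and Proposition \ref{induced}, $\phi\in\OO(F)$. By Proposition \ref{split}, $K(\phi)$ splits at almost all places, so it is split. Thus $\phi=f+f'$ for a datum over $F$, which we fix.

\textit{Step 3: $J(\EE)\ne0$.} Take $Z=h'$. All eigenvalues of $h+h'$ are even, so $V_{1-}=V(h+h')$. Hence $\EE(V_{1-},f+f')\neq0$. For $t<1$, the element $f'$ has eigenvalue $-2t>-2$. By Lemma \ref{exchange}, if $\EE(V_{t+},f+f')\neq0$ then $\EE(V_{t-}W_t,f+f')\neq0$, and so $\EE(V_{t-},f+f')\neq0$. Letting $t$ decrease to $0$ gives $\EE(U,f+f')\ne0$. As $\psi_{f'}$ is trivial on $U$, this says that $J(\EE)\neq0$.

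\textit{Step 4: cuspidality and matching.} Restrict the functions in $J(\EE)$ to $SL_3(\adeles)$. They are left invariant under $SL_3(F)$ and have uniform moderate growth. Their constant terms along the two maximal parabolic subgroups are the coefficients $\EE(N_ZU,f)$ for $Z=Z_1,Z_2$. A Levi subgroup of type $E_6+A_1$ contains no conjugate of $M$, so the constant term of $\EE$ along $Q_Z$ vanishes. By Proposition \ref{constant}, our functions are cuspidal.

They are therefore rapidly decreasing, and they have a nonzero projection to an irreducible cuspidal representation $\rho_0$ of $SL_3(\adeles)$. For almost all $v$, the component $\rho_{0,v}$ is an unramified quotient of $J(\EE_v)$, hence a subquotient of $J(I(u_v))$. By Theorem \ref{local}, $\Ad c(\rho_0)=c(\Sigma)$. Finally, $\rho_0$ occurs in the restriction of a cuspidal representation $\rho$ of $GL_3(\adeles)$ \cite[Chapter 4]{HS}.
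\qed

\section{Whittaker functionals}

\subsection{The stable trace formula}

Let $G$ be the split group of type $G_2$. For a twisted space $X$, write $I^X$ for the discrete part of its trace formula. It is the sum of the twisted trace on the discrete spectrum and of terms indexed by triples $(M,\xi,w)$. Here $M$ is a proper Levi subgroup, $\xi$ is a discrete automorphic representation of $M$, and $w$ is a regular element of the twisted Weyl set which fixes $\xi$. The stabilization \cite[X.8]{MW3} is the identity
$$I^X=\sum_H\iota(X,H)\,\TT S^H,$$
where $H$ runs over the elliptic endoscopic data and $\TT$ denotes transfer of distributions.

We fix a large finite set $V$ of places and use test functions unramified outside $V$. The identity splits according to the family $c$ of Satake parameters, and we write $I^X_c$ and $S^H_c$ for the parts lying over $c$. It also splits according to the archimedean infinitesimal character. The resulting expansions in characters are admissible, so their coefficients can be compared. If $S^H_c\neq0$, then $c$ comes from a discrete representation of a Levi subgroup of $H$ or of an iterated endoscopic group of $H$.

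We need the four spaces below. Here $K/F$ is cyclic of prime degree, $\gamma$ generates its Galois group, and $\theta_0$ is the pinned involution of $D$ which fixes $r_1$.
\begin{center}
\begin{tabular}{c|c}
$X$ & dual groups $\hat H$\\ \hline
a form $G'$ of $G$ & $G_2$,\quad $SO_4$,\quad $SL_3$\\
$(\Res_{K/F}G)\gamma$ & $G_2$,\quad $SO_4$,\quad $SL_3$\\
$D\theta$ & $G_2$,\quad $SO_4$,\quad $PGL_3$\\
$D\theta_0$ & $Spin_7$,\quad $(Sp_4\times SL_2)/\mu_2$
\end{tabular}
\end{center}
In each case the ambient dual group is simply connected. So the twisted centralizers are connected, and all the groups $H$ are split. In the first three rows the data have no outer automorphisms, and the formula of \cite[VI.5.1]{MW3} gives $\iota(X,H)=|Z(\hat H)|^{-1}$. In particular, $G$ and $SL_3$ both occur for $D\theta$ with coefficient $1$.

Call a family $c$ in $G_2(\CC)$ \textbf{exotic} if $\std c$ is not automorphic. A \textbf{counterexample} is a pair $(F,c)$, where $c$ is the family of a cuspidal representation of $G(\adeles_F)$ and $c$ is exotic. We also write $c$ for its image in $Spin_8(\CC)$.

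\begin{lem}\label{exotic}
Let $c$ be exotic. Then $S^G_c$ is the trace on the part of the cuspidal spectrum of $G$ with family $c$, and
\begin{equation}\label{tw}
I^{D\theta}_c=\TT S^G_c+\TT S^{SL_3}_c.
\end{equation}
If Theorem \ref{main} fails over $F$, then there is a counterexample over $F$.
\end{lem}
\proof
A family from $PGL_3$ has image $1\boxplus\tau\boxplus\tau^\vee$ in $GL_7$. A family from $SO_4$, from one of its endoscopic groups, or from a Levi subgroup of $G$, has image $\Ad\tau\boxplus(\tau\boxtimes\tau')$ for isobaric representations $\tau,\tau'$ of $GL_2$. None of these is exotic. So for every form $G'$, the distribution $I^{G'}_c$ is the trace on the cuspidal spectrum and equals the transfer of $S^G_c$. If $c$ occurs for $G'$, then $S^G_c\neq0$, so $c$ occurs for $G$. The term for $SO_4$ in the formula for $D\theta$ vanishes for the same reason.
\qed

We need one analytic fact about $G_2$. Gurevich and Segal \cite{GuS,Se1} represent the standard L-function of an arbitrary cuspidal representation by an integral against a degenerate Eisenstein series on a form of $Spin_8$. Segal \cite{Se2} determined the poles of this series. Their results give the following.

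\begin{thm}[Gurevich, Segal]\label{segal}
Let $\pi$ be a cuspidal representation of $G(\adeles)$, and let $\chi$ be a Hecke character of finite order with $\chi^2\neq1$. For sufficiently large $S$, the function $L^S(s,\pi\otimes\chi,\std)$ is holomorphic at $s=1$.
\end{thm}

Let $n_A(c)$ be the number of cuspidal representations $\rho$ of $GL_3$, up to twist, with $\Ad c(\rho)=1\oplus\std c$.

\begin{lem}\label{SL3}
For a counterexample $(F,c)$, the distribution $S^{SL_3}_c$ is the trace on the part of the cuspidal spectrum of $SL_3$ lying over $c$. For each archimedean infinitesimal character, this part has finite length.
\end{lem}
\proof
Suppose that $\Ad c(\rho)=1\oplus\std c$ with $\rho$ isobaric. If $\rho$ is not cuspidal, then $\rho\boxtimes\rho^\vee$ is automorphic and has two trivial constituents, so $c$ is not exotic. If $\rho$ is cuspidal and $\rho\cong\rho\otimes\chi$ with $\chi\neq1$, then $\chi$ is cubic and
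$$L^S(s,\rho\times\rho^\vee\otimes\chi)/L^S(s,\chi)^2$$
has a pole at $s=1$. This contradicts Theorem \ref{segal}. So neither Levi subgroups nor endoscopic tori of $SL_3$ contribute, which proves the first claim.

By the functional equation, $\prod_{v\in V}\gamma(s,\rho_v\times\rho_v^\vee,\psi_v)$ depends only on $c$. Once the infinitesimal character is fixed, this bounds the conductors of the $\Ad\rho_v$. It therefore bounds the depth of the restrictions of the $\rho_v$ to $SL_3(F_v)$. Finiteness follows from Harish-Chandra's theorem.
\qed

\subsection{Local transfer}

In this subsection $k=F_v$ is $p$-adic or complex. The virtual characters of a group, or of the coset $D(k)\theta$, have a basis of standard characters. They are thus graded by the dominant real exponent $\nu$ of the standard module. For $G$, $SL_3$ and $D\theta$, we regard $\nu$ as a dominant element of the Lie algebra of the common dual torus. Call $\nu$ \textbf{small} if its eigenvalues in $r_1$ are less than $\frac12$. The roots of $G_2(\CC)$ then take values less than $1$ on $\nu$. An exponent dominated by a small one is small.

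For a virtual character $\Theta$, let $\wh(\Theta)$ be the virtual dimension of its space of Whittaker functionals. For a twisted virtual character, let $\wh(\Theta)$ be the trace of $\theta$ on this space. The Whittaker datum is the one given by $\psi$ and the pinning. Transfer factors are normalized by this datum, and measures as in \cite[I.2.4]{MW3}.

\begin{thm}[Gan--Savin \cite{GS2}, Takanashi \cite{Tak}]\label{tak}
Let $k$ be $p$-adic. The tempered representations of $G(k)$ are partitioned into packets, indexed by the tempered parameters $\phi$. The members $\sigma$ of a packet correspond to the irreducible representations $\rho_\sigma$ of the component group of $\phi$, and only the member with trivial $\rho_\sigma$ is generic. For $s$ in the component group, $\sum_\sigma\tr\rho_\sigma(s)\,\Theta_\sigma$ is the transfer of the corresponding stable character of the endoscopic group attached to $s$. For $s=1$ this is a stable character $S_\phi$. The transfer of $S_\phi$ to $D(k)\theta$ is the sum of twisted characters of the members of a tempered packet of $D(k)$ with $r_1$-parameter $1\oplus\std\phi$.
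\end{thm}

If $\phi$ is not tempered, or if $k=\CC$, let $S_\phi$ be the character of the standard module attached to $\phi$. It is induced from a generic representation of $GL_2$ or of the torus. Let $\sigma_\phi$ be the Langlands quotient in these cases, and the generic member of the packet otherwise.

\begin{lem}\label{loc}
\begin{enumerate}
\item The $S_\phi$ form a basis of the stable virtual characters of $G(k)$, and $\wh(S_\phi)=1$.
\item The representation $\sigma_\phi$ occurs once in $S_\phi$. If it occurs in $S_{\phi'}$ with $\phi'\neq\phi$, then the exponent of $\phi'$ strictly dominates that of $\phi$ and is not small.
\item The transfers $\TT S_\phi$ to $D(k)\theta$ are nonzero, and distinct ones have no twisted standard character in common.
\item For $H=G$ or $SL_3$, the transfer of stable virtual characters from $H(k)$ to $D(k)\theta$ preserves the grading by $\nu$ and the functional $\wh$.
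\end{enumerate}
\end{lem}
\proof
(1) For $s\neq1$, the sums in Theorem \ref{tak} are transfers of stable discrete series characters of proper endoscopic groups. They are elliptic, and they are orthogonal to stable characters for the elliptic pairing \cite{Ar1}. So no nonzero combination of them is stable. Together with the $S_\phi$ they span all virtual characters. Each $S_\phi$ has exactly one generic constituent, which occurs once.

(2) This follows from the Langlands classification and the following fact. A standard module with generic inducing data is irreducible if all roots of the dual group are less than $1$ on its exponent. For $p$-adic $k$ this is a case of the standard module theorem \cite{HM}. For $k=\CC$ it is the usual criterion for principal series.

(3) Transfer commutes with parabolic induction. So by Theorem \ref{tak} and analytic continuation in the exponent, $\TT S_\phi$ is nonzero and involves only standard modules with $r_1$-parameter $1\oplus\std\phi$. This determines $\phi$ \cite[Lemma 2.4]{GS2}. For $k=\CC$, principal series transfer to twisted principal series.

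(4) Transfer preserves temperedness \cite[XI]{MW3} and commutes with induction, so it preserves $\nu$. The transfer factor is trivial on the split torus. Hence a principal series transfers to a twisted principal series, with $\theta$ acting naturally on functions. The Jacquet integral shows that both have $\wh=1$. This settles the case $k=\CC$.

For $p$-adic $k$, multiply a character by the square root of the Weyl discriminant, and take its limit along the regular elements of the split torus. The limit is taken at $1$ for $H$, and at $\theta$ for $D\theta$. Only regular nilpotent orbits in the local character expansion survive. So the limit is a fixed nonzero multiple of $\wh$. This holds by \cite{MW1} for stable characters of $H$, and by the twisted version of Konno and Varma \cite{Ko,Va} for $D\theta$. On the split torus, transfer is a finite sum over Weyl translates, so it multiplies the limit by a constant. Therefore $\wh(\TT\Theta)$ is a constant multiple of $\wh(\Theta)$. Principal series show that the constant is $1$.
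\qed

\subsection{An inequality}

Let $n_D(c)$ be the number of irreducible summands of the discrete spectrum of $D$, counted with multiplicity, which have family $c$ and are generic at every place. Call $\Sigma$ \textbf{discrete} if it is a sum of distinct orthogonal cuspidal representations.

\begin{prop}\label{ineq}
Let $(F,c)$ be a counterexample with $F$ totally complex. Then $I_c^{D\theta}\neq0$. If $1\oplus\std c$ is the family of a discrete $\Sigma$, then
$$n_A(c)+1\leq n_D(c).$$
\end{prop}
\proof
Assume either that $I^{D\theta}_c=0$ or that $\Sigma$ exists and is discrete. Fix an archimedean infinitesimal character for $D$, and consider the corresponding part of (\ref{tw}) as an identity at the places in $V$.

In the second case $I^{D\theta}_c$ has no terms from proper Levi subgroups, since these would make $\Sigma$ contain some $\tau\boxplus\tau^\vee$. By \cite{Ar2}, the local components of the finitely many representations that occur are constituents of standard modules with the exponents of $\Sigma_v$. So in both cases, $I^{D\theta}_c$ is a finite combination of twisted standard characters whose exponents are small at every place.

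By Lemma \ref{SL3}, $S_c^{SL_3}$ is a finite sum. Generic unitary representations of $GL_3(F_v)$ are standard. So $S_c^{SL_3}$ is a nonnegative combination of stable standard characters, each with $\wh=1$. By Lemma \ref{loc}(1) we can write
$$S_c^G=\sum_\phi\lambda_\phi\bigotimes_{v\in V}S_{\phi_v}.$$
This sum is finite, by (\ref{tw}) and Lemma \ref{loc}(3).

Let $\nu=(\nu_v)$ be maximal, for the product of the dominance orders, among the exponents occurring in $S^G_c$ or $S^{SL_3}_c$. If $\phi$ has exponent $\nu$, then $\lambda_\phi$ is the multiplicity of $\otimes\sigma_{\phi_v}$ in the cuspidal spectrum, by Lemmas \ref{exotic} and \ref{loc}(2). So $\lambda_\phi\geq0$. By Lemma \ref{loc}(4), the part of $I^{D\theta}_c$ with exponent $\nu$ has $\wh>0$. Since $S^G_c\neq0$ for some infinitesimal character, this shows that $I_c^{D\theta}\neq0$.

It also shows that every maximal exponent is small. Hence all exponents are small, and by Lemma \ref{loc}(2) every $\lambda_\phi$ is a multiplicity. Now sum over infinitesimal characters. We obtain $\wh(S^G_c)\geq1$.

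The restriction of a cuspidal representation of $GL_3$ to $SL_3$ has a summand with nonzero Whittaker coefficient. Restrictions of representations which are not twists of one another have no irreducible subspace in common \cite[Chapter 4]{HS}. So, on taking $V$ large, $\wh(S_c^{SL_3})$ is at least $n_A(c)$.

On the other side, a summand of the discrete spectrum of $D$ contributes to $\wh(I_c^{D\theta})$ only if it is generic at all places in $V$. Its components outside $V$ are unramified with small exponents, so they are generic too. As $\theta$ has finite order, $|\wh(I^{D\theta}_c)|\leq n_D(c)$. Apply $\wh$ to (\ref{tw}).
\qed

\begin{prop}\label{mult}
Let $1\oplus\std c$ be the family of a discrete $\Sigma$, and suppose that $\Sigma\not\cong\Sigma\otimes\eta$ for every quadratic $\eta\neq1$. Then $n_D(c)\leq2$. If $\Sigma$ has a constituent of odd degree, then $n_D(c)\le1$.
\end{prop}
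\proof
In Arthur's multiplicity formula for $SO_8$, the parameter $\Sigma$ has multiplicity $m=1$ if some constituent has odd degree, and $m=2$ otherwise \cite[Theorem 1.5.2]{Ar2}.

Xu deduces from this the corresponding part of the spectrum of $GSO_8$; see \cite[Proposition 5.11]{Xu1} and \cite[\S1]{Xu2}. His result concerns representations taken modulo $\theta_0$ at each place, and modulo twists by adelic quadratic characters of the similitude factor. Each such class contributes either nothing, or $m$ copies of the twists $\tilde\pi\otimes\eta$ of a single member $\tilde\pi$. Here $\eta$ runs over the quadratic Hecke characters modulo a subgroup which fixes $\tilde\pi$.

A local packet of $SO_8$ has one generic member for each Whittaker datum \cite{At,Va}. So the everywhere generic representations form a single class. Twisting by $\eta$ multiplies the families $r_2c$ and $r_3c$ by $\eta$, and both are equal to $c(\Sigma)$. Since $c$ is fixed by $\theta_0$, at most one twist has family $c$. Thus $n_D(c)\leq m$.
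\qed

\section{Base change and functoriality}

\subsection{Base change of counterexamples}

The positivity argument in the next lemma is modelled on Labesse's treatment of base change \cite{Lab}.

\begin{lem}\label{bc}
Let $(F,c)$ be a counterexample, and let $K/F$ be cyclic of prime degree. If the base change $c_K$ is exotic, then $(K,c_K)$ is a counterexample.
\end{lem}
\proof
Every family $c'$ over $F$ with $c'_K=c_K$ is exotic, since base change preserves automorphy on $GL_7$. So the $c_K$-part of the trace formula for $(\Res_{K/F}G)\gamma$ is the transfer of $\sum_{c'}S^G_{c'}$. By Lemma \ref{exotic}, each $S^G_{c'}$ is the trace on a part of the cuspidal spectrum. At the places in $V$, every function supported near the identity is a transfer \cite[\S3.3]{Lab}. Choose one of the form $g*g^*$ which has nonzero trace on a cuspidal representation with family $c$. The sum is then positive. So $c_K$ comes from a discrete representation of a Levi subgroup of $G$ over $K$. As $c_K$ is exotic, it is the family of a cuspidal representation of $G$.
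\qed

\begin{lem}\label{complex}
If there is a counterexample, then there is one over a totally complex field.
\end{lem}
\proof
Let $(F,c)$ be a counterexample. Transfer of stable characters from $G$ to $D\theta$ is injective. At finite and complex places this is Lemma \ref{loc}(3). At a real place, $\TT\Theta(\delta)$ is a nonzero multiple of the value of $\Theta$ at the norm of $\delta$, and every strongly regular stable class is a norm. Indeed, for a $\theta$-stable maximal torus $T$, the cokernel of $T(\mathbb R)\to T_\theta(\mathbb R)$ is killed by both $2$ and $3$. By (\ref{tw}), it follows that $I_c^{D\theta}\neq0$ or $S_c^{SL_3}\neq0$.

In the first case, $1\oplus\std c=c(\Sigma)$ for an isobaric $\Sigma$ with no trivial constituent. Choose a totally complex quadratic extension $K/F$ whose character is not a constituent of $\Sigma$. Then $\Sigma_K$ has no trivial constituent, so $c_K$ is exotic.

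In the second case, $1\oplus\std c=\Ad c(\rho)$ with $\rho$ cuspidal. Let $K/F$ be any totally complex quadratic extension. Then $\rho_K$ is cuspidal, so $c_K$ is exotic by Lemma \ref{adj}. In both cases Lemma \ref{bc} applies.
\qed

\begin{prop}\label{discrete}
Let $(F,c)$ be a counterexample with $F$ totally complex. Then $1\oplus\std c$ is the family of a discrete $\Sigma$, and no constituent of $\Sigma$ is a character.
\end{prop}
\proof
By Proposition \ref{ineq}, $c$ comes from a term $(M,\xi,w)$ of $I^{D\theta}$, where we now allow $M=D$. So $1\oplus\std c=c(\Sigma)$ with $\Sigma$ of Arthur type. As $c$ is exotic, $\Sigma$ has no trivial constituent. By Proposition \ref{shape}, its constituents are unitary and none is a quadratic character.

Suppose that a character $\eta$ with $\eta^2\neq1$ is a constituent. It must come from a factor $GL_1$ of the Levi subgroup of $SO_8$ over $M$. So it is a restriction of the central character of $\xi$. This central character is fixed by the regular element $w$, so it has finite order. But $L^S(s,\Sigma\otimes\eta^{-1})/L^S(s,\eta^{-1})$ has a pole at $s=1$, contrary to Theorem \ref{segal}. So no constituent is a character.

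Suppose that $M\neq D$. The conjugacy class of $M$ is stable under $\theta$, so $M$ is a torus or has type $A_1$, $A_2$ or $3A_1$. In the first three cases the Levi subgroup of $SO_8$ has a factor $GL_1$, which gives a character in $\Sigma$. In the last case it is $GL_2\times SO_4$. The element $w$ permutes the three factors $A_1$ cyclically. So the two representations of $GL_2$ which give the component on $SO_4$ are twists of each other \cite{Ra1}. Their tensor product occurs in $\Sigma$ and contains a character. Hence $M=D$, and $\Sigma$ is discrete by \cite[Theorem 1.5.2]{Ar2}.
\qed

\subsection{Proof of Theorem \ref{main}}

Uniqueness follows from \cite{JS}. Suppose that existence fails. By Lemmas \ref{exotic} and \ref{complex} there is a counterexample $(F,c)$ with $F$ totally complex. Let $\Sigma$ be as in Proposition \ref{discrete}. Since $\Sigma$ contains no character, $\Sigma_K$ has no trivial constituent for any cyclic $K/F$ of prime degree. So by Lemma \ref{bc}, every such base change is again a counterexample.

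Among the counterexamples over totally complex fields, choose one for which $\Sigma$ has the largest number of constituents. After further quadratic base changes, all constituents have trivial central character. By maximality, no constituent is isomorphic to a nontrivial twist of itself, since it would then decompose under a cyclic base change.

An orthogonal cuspidal representation of $GL_2$ is dihedral, so there is no constituent of degree $2$. The degrees are therefore $(8)$, $(5,3)$ or $(4,4)$. Proposition \ref{shape}(3) excludes $(4,4)$. In the other two cases $\Sigma$ has no nontrivial self-twist, and Proposition \ref{mult} applies.

\textit{Degree $(8)$.} By Theorem \ref{descent} there is a cuspidal $\rho$ with $\Ad c(\rho)=c(\Sigma)$. Its contragredient has the same property. If $\rho^\vee$ were a twist of $\rho$, then $\rho$ would be a twist of a self-dual cuspidal representation $\rho'$. In that case $\Ad c(\rho')$ would contain a twist $c'$ of $c(\rho')$, namely $\Lambda^2c(\rho')$, and $\rho'$ would be a twist of some $\Ad\tau$ with $\tau$ on $GL_2$. Then $c(\Sigma)$ would be the family of the sum of $\Ad\tau$ and a twist of $\Sym^4\tau$, which is automorphic by \cite{Kim} and not cuspidal. So $n_A(c)\geq2$. Propositions \ref{ineq} and \ref{mult} now give $3\leq n_D(c)\leq2$, which is absurd.

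\textit{Degrees $(5,3)$.} Write $\Sigma=B\boxplus A$, with $A$ of degree $3$. Propositions \ref{ineq} and \ref{mult} give
$$n_D(c)=1,\qquad n_A(c)=0.$$
The unique everywhere generic summand with family $c$ is stable under $\theta_0$, and it has multiplicity one. As $\Sigma$ is discrete, $I_c^{D\theta_0}$ has no terms from Levi subgroups. By linear independence of twisted characters, $I_c^{D\theta_0}\neq0$. So $S^H_c\neq0$ for an endoscopic group $H$ of $D\theta_0$.

If $\hat H=Spin_7$, then $r_1$ restricts to $1\oplus\mathbf 7$. Arthur's transfer for $Sp_6$ and its endoscopic groups then shows that $\Sigma$ has a trivial constituent, which is false. So $\hat H=(Sp_4\times SL_2)/\mu_2$. On this group $r_1=\mathbf 5\oplus\mathbf 3$ and $r_2=\mathbf 4\otimes\mathbf 2$.

Since $B$ and $A$ are cuspidal, $c$ does not come from a proper Levi subgroup or a proper endoscopic group of $H$. So it comes from a discrete representation of $H=(Sp_4\times SL_2)/\mu_2$. Extend this representation to $GSp_4\times GL_2$ \cite[Chapter 4]{HS}, and transfer the first factor to $GL_4$ \cite{GT}. We obtain isobaric representations $\Pi_4$ of $GL_4$ and $\tau$ of $GL_2$, with unitary central characters, such that
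$$A=\Ad\tau,\qquad\Lambda^2c(\Pi_4)\otimes\omega_\tau=1\oplus c(B),\qquad c(\Sigma)=r_2c=c(\Pi_4)\otimes c(\tau).$$
The first two equations force $\tau$ and $\Pi_4$ to be cuspidal. By the third,
$$L^S(s,\Sigma\times A)=L^S(s,\Pi_4\times\tau)\,L^S(s,\Pi_4\times\Sym^3\tau\otimes\omega_\tau^{-1}).$$
The left side has a pole at $s=1$. Hence $\Pi_4^\vee=\Sym^3\tau\otimes\omega_\tau^{-1}$. It follows that $c(B)=\Sym^4c(\tau)\otimes\omega_\tau^{-2}$, and so $c(\Sigma)=\Ad c(A)$. This gives $n_A(c)\geq1$, a contradiction.

There is therefore no counterexample, and Theorem \ref{main} is proved.
\qed

\end{document}
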